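\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Positively curved torus quotients of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\text{\bf R}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\HH{\text{\bf H}}
\def\Ca{\text{\bf Ca}}
\def\arrow{\rightarrow}
\def\quot{/\negthinspace /}
\def\qed{\ QED \vspace{0.2in}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\kk{\mathfrak{k}}
\def\m{\mathfrak{m}}
\def\ttt{\mathfrak{t}}
\def\aaa{\mathfrak{a}}
\def\lll{\mathfrak{l}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\maketitle

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{convention}[theorem]{Convention}

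Call a Riemannian manifold a {\it torus quotient} if it is the quotient of a
closed homogeneous Riemannian manifold by a free isometric action of a torus,
possibly trivial. Torus quotients are biquotients, and they include all the
classical manifolds of positive sectional curvature. The homogeneous ones were
classified by Berger \cite{Berger}, Wallach \cite{Wallach}, Aloff and Wallach
\cite{AW}, and B\'erard-Bergery \cite{BB}. The inhomogeneous ones, in dimensions
6, 7 and 13, were found by Eschenburg \cite{Eschenburg82, EschenburgHab} and
Bazaikin \cite{Bazaikin}, who divided $SU(3)$ and $SU(5)/Sp(2)$ by circles and,
in one case, by a 2-torus.

Totaro \cite{Totaro} and Kapovitch and Ziller \cite{KZ} showed how to classify
biquotients as manifolds, by cutting down the groups needed to describe them.
Much less is known about which biquotients are positively curved in a quotient
metric. One difficulty is that cutting down the groups also cuts down the supply
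of metrics, as Wilking's examples of almost positive curvature make clear
\cite{Wilking}. The existing classifications assume that the group is simple and
that its left-invariant metric is also right-invariant under a maximal torus.
Under those two assumptions, Eschenburg \cite{EschenburgHab} settled the case of
even dimension and the case of rank 2, and Bock \cite{Bock} settled some further
cases of odd dimension. Ziller gives an account of this work in
\cite{ZillerHab, Zillersurvey}.

This paper classifies all simply connected torus quotients of positive curvature,
with no assumption on the transitive group, the isotropy group, or the
homogeneous metric (Theorem \ref{main}). The answer is exactly the list of known
examples, including the known inequalities on the weights of the Eschenburg and
Bazaikin spaces. In particular, above dimension 24 there are only the rank-one
symmetric spaces. In the language of biquotients, this covers every $G\quot U$
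such that $U$ acts on the left through an abelian group, for every compact
connected group $G$ and every left-invariant metric on $G$ preserved by $U$
(Corollary \ref{biquot}).

The classification rests on a general fact which runs opposite to O'Neill's
formula: positive curvature can be lifted from a torus quotient. Suppose that a
compact semisimple group acts isometrically on a closed manifold $N$, and that the
quotient of $N$ by a freely acting torus in that group has positive curvature.
Then $N$ itself has an invariant metric of positive curvature (Theorem \ref{lift}
and Corollary \ref{toruslift}). For a group with center, one has to divide $N$ by
the center first. This reduces our problem to the homogeneous classification. It
also explains why the Eschenburg and Bazaikin spaces come from the same groups as
the Aloff-Wallach and Berger spaces, and why nothing else appears.

For quotients by arbitrary compact groups, we extend Berger's theorem on the zeros
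of Killing fields to symmetries of $N$ which do not descend to the quotient
(Theorem \ref{rank}). It follows that a positively curved biquotient $G\quot U$
has $\rank U\geq \rank G-1$ for any left-invariant metric, which Eschenburg had
proved for torus-invariant metrics. So Hopf's prediction of positive Euler
characteristic in even dimensions holds for every Riemannian quotient of a
homogeneous space (Corollary \ref{hopf}). Recent preprints construct positive
curvature on $S^2\times S^2$ \cite{BH}, on $S^2\times S^3$
\cite{GFL23, Ottenburger}, and on $S^3\times S^3$ \cite{GFL33}. By our results,
none of these manifolds is a positively curved torus quotient, and
$S^3\times S^3$ is not a positively curved quotient of a homogeneous space by any
free action, however large the groups are taken to be.

We do not classify the positively curved quotients by nonabelian groups. For
those, our results are the rank inequality and Corollaries \ref{toruslift} and
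\ref{split}.

\tableofcontents

\section{Notation}
\label{notation}

Manifolds are closed and connected. A manifold of {\it positive curvature} has
dimension at least 2 and positive sectional curvature. We write
$R(v,w)=\la R(v,w)w,v\ra$ for the unnormalized sectional curvature. The group
$Sp(n)$ has rank $n$.

Let a compact connected Lie group $G$ act isometrically on a manifold $N$. Fix an
$\Ad$-invariant inner product $Q$ on $\g$. Each $Z\in\g$ gives a Killing field
$Z^*$ on $N$, and $[X^*,Z^*]=-[X,Z]^*$. The {\it moment} of a tangent vector $v$
is the element $\mu(v)\in\g$ defined by
$$Q(\mu(v),Z)=\la v,Z^*\ra \quad\text{for all }Z\in\g.$$
It satisfies $\mu(gv)=\Ad(g)\mu(v)$. For a closed subgroup $H$, we call $v$
{\it $H$-horizontal} if it is orthogonal to the $H$-orbit. Equivalently,
$\mu(v)\perp\h$.

Suppose that $H$ acts with finite isotropy groups, so that $N/H$ is a Riemannian
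orbifold. For $H$-horizontal vectors $v,w$ at a point $p$, O'Neill's formula
\cite{ONeill} can be written
\begin{equation}
\label{oneill}
R_{N/H}(v,w)=R(v,w)+3\max_{Z\in\h,\ Z\neq 0}
\frac{\la\nabla_vZ^*,w\ra^2}{|Z^*(p)|^2}.
\end{equation}
Indeed, $\la\nabla_vw,Z^*\ra=-\la\nabla_vZ^*,w\ra$ when $w$ is extended to a
horizontal field. If $H$ is finite, the last term is read as zero.

\begin{lemma}
\label{killing}
Let $X\in\g$, $v=X^*(p)$, and let $w\in T_pN$ satisfy $[X,\mu(w)]=0$. Then
$$\la\nabla_vZ^*,w\ra=-\la\nabla_wX^*,Z^*\ra\quad\text{for all }Z\in\g.$$
If $H$ acts with finite isotropy groups and $gv$, $gw$ are $H$-horizontal for some
$g\in G$, then
$$R_{N/H}(gv,gw)\leq R(v,w)+3|\nabla_wX^*|^2.$$
\end{lemma}

{\bf Proof. }We have $\nabla_{X^*}Z^*=\nabla_{Z^*}X^*-[X,Z]^*$. The last term has
inner product $Q([X,Z],\mu(w))=0$ with $w$. Since $\nabla X^*$ is skew-symmetric,
the first statement follows. For the second, apply (\ref{oneill}) to $v$, $w$ and
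the subgroup $g^{-1}Hg$, and use the Cauchy-Schwarz inequality. \qed

We will use the classification of homogeneous spaces in the following form
\cite{Berger, Wallach, AW, BB}. A complete modern proof is given by Wilking and
Ziller \cite{WZ}.

\begin{theorem}
\label{homog}
Let $G$ be a simply connected compact Lie group acting with finite kernel on a
simply connected manifold $B=G/K$. If $B$ has an invariant metric of positive
curvature, then one of the following holds.

(1) $B$ is a sphere of dimension at least 3, and $G$ acts linearly.

(2) $B=\C\P^n$ with $n\geq 1$, and $G$ is $SU(n+1)$ or $Sp((n+1)/2)$.

(3) $B$ is $\HH\P^n$ with $n\geq 2$, $\Ca\P^2$, $Sp(3)/Sp(1)^3$, or $F_4/Spin(8)$.
Here $K$ is semisimple and has the same rank as $G$.

(4) $B$ is the Berger space $SO(5)/SO(3)$, where $SO(3)$ acts irreducibly on
$\R^5$, and $G=Spin(5)$.

(5) $G=SU(3)$, and $K$ is a maximal torus or a circle
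$\diag(z^{k_1},z^{k_2},z^{k_3})$ with all $k_i\neq 0$.

(6) $G=SU(3)\times SU(2)$, and the factor $SU(3)$ acts transitively on $B$ with
isotropy group $\diag(z,z,z^{-2})$.

(7) $G=SU(5)$ and $K=Sp(2)\cdot S^1\subset S(U(4)\times U(1))$.
\end{theorem}

\section{The torus quotients that have positive curvature}
\label{positive}

Let $p=(p_1,p_2,p_3)$ and $q=(q_1,q_2,q_3)$ be triples of integers with the same
sum. The circle acts on $SU(3)$ by
$$g\mapsto \diag(z^{p_1},z^{p_2},z^{p_3})\, g\,
\diag(z^{q_1},z^{q_2},z^{q_3})^{-1}.$$
When this action is nontrivial and free modulo its kernel, the quotient is the
{\it Eschenburg space} $E_{p,q}$, of dimension 7. We call it {\it positive} if no
$q_i$ lies in the closed interval $[\min p,\max p]$. The Aloff-Wallach spaces are
the case $p=0$. The {\it twisted flag manifold} is the quotient of $SU(3)$ by the
free action $g\mapsto \diag(z,w,zw)\,g\,\diag(1,1,z^2w^2)^{-1}$ of a 2-torus.

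Next, write
$$SU(5)/Sp(2)=U(5)/(Sp(2)\times U(1)),$$
where $Sp(2)\times U(1)\subset U(4)\times U(1)$. For integers $q_1,\ldots,q_5$, the
circle acts on this manifold through left multiplication by
$\diag(z^{q_1},\ldots,z^{q_5})$. When the action is nontrivial and free modulo its
kernel, the quotient is a {\it Bazaikin space}, of dimension 13. We call it
{\it positive} if $q_a+q_b>0$ for all $a\neq b$.

\begin{theorem}
\label{main}
A simply connected manifold is diffeomorphic to a torus quotient of positive
curvature if and only if it is diffeomorphic to one of the following.

(1) A sphere $S^n$ with $n\geq 2$, $\C\P^n$, $\HH\P^n$, or $\Ca\P^2$.

(2) One of Wallach's flag manifolds $SU(3)/T^2$, $Sp(3)/Sp(1)^3$, $F_4/Spin(8)$,
or the Berger space $SO(5)/SO(3)$.

(3) A positive Eschenburg space, or the twisted flag manifold.

(4) A positive Bazaikin space.
\end{theorem}

{\bf Proof. }Here we deal with the ``if'' direction, which is a matter of
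recalling the known metrics. The converse takes up sections \ref{simplify} to
\ref{su5}.

The manifolds in (1) and (2) have homogeneous metrics of positive curvature.
Eschenburg's metrics on the manifolds in (3) are induced by left-invariant metrics
on $SU(3)$ which are right-invariant under a subgroup $U(2)$ containing the
diagonal torus \cite{EschenburgHab, ZillerHab}. The metrics of positive curvature
on the manifolds in (4) are induced by a left-invariant metric on $SU(5)$ which is
right-invariant under $S(U(4)\times U(1))$ \cite{Bazaikin, DE}. They are therefore
circle quotients of a homogeneous metric on $SU(5)/Sp(2)$. \qed

The theorem also applies to the universal cover of any positively curved torus
quotient $M=N/T$. Indeed, $\pi_1M$ is finite, and the pullback of the principal
bundle $N\arrow M$ to the universal cover of $M$ is a finite Riemannian covering of
$N$. So it is again homogeneous.

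For a closed connected subgroup $U$ of $G\times G$, write $U_L$ and $U_R$ for its
two projections. Suppose that $U$ acts freely on $G$ by left and right
translation. Then every left-invariant metric on $G$ which is right-invariant
under $U_R$ induces a metric on the biquotient $G\quot U$. We call these the
{\it quotient metrics} on $G\quot U$.

\begin{corollary}
\label{biquot}
Let $G$ be any compact connected Lie group, and let $G\quot U$ be a biquotient with
$U_L$ abelian. If some quotient metric on $G\quot U$ has positive curvature, then
the universal cover of $G\quot U$ is one of the manifolds in Theorem \ref{main}.
\end{corollary}

{\bf Proof. }Let $K=U\cap(1\times G)$. Then $G/K$ is a homogeneous Riemannian
manifold, and the torus $U/K\cong U_L$ acts on it freely and isometrically with
quotient $G\quot U$. \qed

\section{Lifting positive curvature}
\label{lifting}

The tool in this section is Cheeger's deformation of a metric along the orbits of
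a group \cite{Cheeger}, whose curvature was studied in detail by M\"uter
\cite{Muter}. Searle and Wilhelm used it to lift positive Ricci curvature from an
orbit space \cite{SW}. For sectional curvature, the point is that after a long
deformation only the planes whose moments commute can fail to be positively
curved, and the group can move those planes into horizontal position.

\begin{theorem}
\label{lift}
Let a compact connected Lie group $G$ act isometrically on $N$. Let $H$ be a closed
subgroup acting with finite isotropy groups such that $N/H$ has positive
curvature. Let $A$ be a closed normal subgroup of $G$ whose orbits in $N$ all have
the same type. Assume that for any two commuting elements $x,y$ of $\aaa^{\perp}$,
there is a $g\in G$ such that $\Ad(g)x$ and $\Ad(g)y$ are orthogonal to $\h$.

Then the manifold $N/A$ has a $G$-invariant metric of positive curvature, or has
dimension at most 1.
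\end{theorem}

{\bf Proof. }For $t>0$, give $N\times G$ the product of the given metric with the
bi-invariant metric $Q/t$. The group $G$ acts freely and isometrically by
$g(p,k)=(gp,gk)$. The map $(p,k)\mapsto k^{-1}p$ identifies the quotient with $N$,
and so it defines a new $G$-invariant metric on $N$. Call this Riemannian manifold
$N_t$.

The horizontal vectors at $(p,1)$ are the vectors $(v,-t\mu(v))$ with $v\in T_pN$.
Let $v_t$ be the image of such a vector in $T_pN_t$. The map $v\mapsto v_t$ is a
linear isomorphism. Since $Z^*$ is the image of $(Z^*,0)$, the moment of $v_t$ in
$N_t$ is equal to the moment of $v$ in $N$. In particular, $v_t$ is $A$-horizontal
in $N_t$ exactly when $v$ is $A$-horizontal in $N$.

Apply (\ref{oneill}) to the submersion $N\times G\arrow N_t$. Write
$c=[\mu(v),\mu(w)]$. By the standard formulas for the connection and the curvature
of a bi-invariant metric, we get
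\begin{equation}
\label{cheeger}
R_{N_t}(v_t,w_t)=R(v,w)+\frac{t^3}{4}Q(c,c)+3\max_{Z\in\g,\ Z\neq 0}
\frac{\big(\la\nabla_vZ^*,w\ra\pm\frac{t}{2}Q(c,Z)\big)^2}{|Z^*(p)|^2+Q(Z,Z)/t}.
\end{equation}
The sign will play no role.

We claim that for $t$ large, every $A$-horizontal plane in $N_t$ has positive
curvature. The theorem then follows from O'Neill's formula for $N_t\arrow N_t/A$.
If the claim is false, there are numbers $t_n\arrow\infty$ and orthonormal
$A$-horizontal pairs $v_n,w_n$ in $N$ for which (\ref{cheeger}) is $\leq 0$. By
compactness, we can assume that these pairs converge to an orthonormal
$A$-horizontal pair $v,w$ at a point $p$.

The curvature of $N$ is bounded, and the last term of (\ref{cheeger}) is
nonnegative. So $t_n^3Q(c_n,c_n)$ is bounded, where $c_n=[\mu(v_n),\mu(w_n)]$. It
follows that $t_nc_n\arrow 0$. In particular, $\mu(v)$ and $\mu(w)$ are commuting
elements of $\aaa^{\perp}$. Passing to the limit in (\ref{cheeger}), with $Z$ held
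fixed, gives $R(v,w)\leq 0$ and
\begin{equation}
\label{limit}
R(v,w)+3\,\frac{\la\nabla_vZ^*,w\ra^2}{|Z^*(p)|^2}\leq 0
\quad\text{for every $Z\in\g$ with }Z^*(p)\neq 0.
\end{equation}

These properties of the pair $v,w$ are preserved by the action of $G$. By
assumption, there is a $g\in G$ such that $gv$ and $gw$ are $H$-horizontal. Then
(\ref{oneill}) and (\ref{limit}) give $R_{N/H}(gv,gw)\leq 0$, a contradiction.
\qed

The assumption of Theorem \ref{lift} holds for tori, by the following known lemma.
It goes back to Kostant \cite{Kostant}; see also D'Andrea and Maffei \cite{DM}.

\begin{lemma}
\label{cartan}
Let $\ttt$ be a Cartan subalgebra of a compact semisimple Lie algebra $\g$. Then
some Cartan subalgebra of $\g$ is orthogonal to $\ttt$.
\end{lemma}

{\bf Proof. }The product of the simple reflections fixes no nonzero vector in
$\ttt$, because the simple roots form a basis of the dual of $\ttt$. Represent this
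element of the Weyl group by an element $n$ of the adjoint group. Then $n$ lies in
some maximal torus, and $\Ad(n)$ is the identity on the Lie algebra $\ttt'$ of that
torus. The orthogonal projection $\g\arrow\ttt$ commutes with $\Ad(n)$. So it sends
$\ttt'$ to zero. \qed

\begin{corollary}
\label{toruslift}
Let a compact connected Lie group $G$ act isometrically on $N$. Let $H$ be a closed
subgroup acting with finite isotropy groups such that $N/H$ has positive
curvature.

(1) If $G$ is semisimple and $H$ is a torus, then $N$ has a $G$-invariant metric of
positive curvature.

(2) Suppose that $G$ acts transitively. Let $A$ be the connected normal subgroup
whose Lie algebra is the sum of the center of $\g$ and those simple ideals in
which the projection of $\h$ is nonabelian. Then $N/A$ is a point or has a
$G$-invariant metric of positive curvature.
\end{corollary}

{\bf Proof. }In case (1), take $A=1$. In case (2), the $A$-orbits are permuted
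transitively by $G$. They have the same type as $A$-spaces up to automorphisms of
$A$ induced by $G$, and these automorphisms are inner because $G$ is the product of
$A$ and a connected group which centralizes $A$.

In both cases, $\aaa^{\perp}$ is a semisimple ideal, and the projection of $\h$ to
it lies in a Cartan subalgebra. Two commuting elements of $\aaa^{\perp}$ lie in a
Cartan subalgebra of $\aaa^{\perp}$, and all Cartan subalgebras are conjugate. So
Lemma \ref{cartan} shows that Theorem \ref{lift} applies. In case (2), $N/A$ is not
a circle, since the semisimple group $G/A$ acts transitively on it. \qed

Theorem \ref{lift} also applies to some nonabelian groups.

\begin{corollary}
\label{split}
Let $G\quot U$ be a biquotient with a quotient metric of positive curvature, where
$G$ is semisimple. If some Cartan subalgebra of $\g$ is orthogonal to the Lie
algebra of $U_L$, then $G/U_R$ is a point or has a $G$-invariant metric of positive
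curvature.
\end{corollary}

{\bf Proof. }Apply Theorem \ref{lift} to the action of $G\times U_R$ on $N=G$, with
$H=U$ and $A=1\times U_R$. As before, $G/U_R$ is not a circle. \qed

For example, consider the inhomogeneous rational homology sphere $G_2\quot SU(2)$
in the classification of \cite{Totaro, KZ}. Both images of $SU(2)$ in $G_2$ lie in
conjugates of $SO(4)$ \cite{KZ}. The symmetric space $G_2/SO(4)$ has rank 2, and so
the orthogonal complement of $\mathfrak{so}(4)$ contains a Cartan subalgebra. No
quotient of $G_2$ by a subgroup of rank 1 occurs in Theorem \ref{homog}. Thus no
left-invariant metric on $G_2$ induces positive curvature on this biquotient,
whichever of the two subgroups is put on the right.

\section{Bounding the rank}
\label{bounding}

For $H=1$, the following theorem is due to Berger \cite{BergerKilling} in even
dimensions; see Grove and Searle \cite{GS} for the general case. For nontrivial
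$H$, the group $G$ need not act on $N/H$ at all. Berger's proof minimizes the
length of one Killing field. We minimize over the Killing field and the point
together, and the extra variable pays for the O'Neill term.

\begin{theorem}
\label{rank}
Let a compact connected Lie group $G$ act isometrically on $N$. Let $H$ be a closed
subgroup acting with finite isotropy groups such that $N/H$ has positive
curvature. Then there is a point $p\in N$ whose isotropy group $G_p$ satisfies
$$\rank G_p+\rank H\geq \rank G-1.$$
\end{theorem}

{\bf Proof. }Let $T_H$ be a maximal torus of $H$, and let $T$ be a maximal torus of
$G$ which contains it. Let $T_1$ be a torus in $G$ of the largest possible
dimension which has a fixed point in $N$. After conjugation, $T_1\subset T$.

Suppose that the theorem is false. Then there are linearly independent vectors
$x,y\in\ttt$ which are orthogonal to $\ttt_1+\ttt_H$. The orthogonal projection of
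$\ttt$ to $\h$ is fixed by $T_H$, and so it lies in $\ttt_H$. Therefore $x$ and $y$
are orthogonal to all of $\h$.

Let $N_1$ be a component of the fixed point set of $T_1$. It is a closed totally
geodesic submanifold, preserved by the centralizer $L$ of $T_1$, which is
connected. Let $\lll_0$ be the orthogonal complement of $\ttt_1$ in $\lll$. By the
choice of $T_1$, the field $Z^*$ has no zero on $N_1$ for $0\neq Z\in\lll_0$. The
moment of any vector tangent to $N_1$ is fixed by $T_1$ and orthogonal to $\ttt_1$,
and so it lies in $\lll_0$. Also, $x$ and $y$ lie in $\lll_0$.

The function
$$\Phi(q,Z)=|Z^*(q)|^2-2Q(x,Z)$$
on $N_1\times\lll_0$ attains its minimum, say at $(p,X)$. Let $v=X^*(p)$.
Differentiating in $Z$ shows that $\mu(v)=x$. Differentiating in $q$ along $Z^*$,
for $Z\in\lll$, gives
$$0=2\la [Z^*,X^*],X^*\ra(p)=-2Q([Z,X],x).$$
So $[X,x]=0$. The centralizer of $x$ in $L$ has $T$ as a maximal torus, and $\Phi$
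is invariant under its action on both variables. Moving $(p,X)$ by this group, we
can assume that $X\in\ttt$.

Let $\nu$ be the normal space in $T_pN_1$ to the orbit $Lp$. The linear map
$\mu\colon T_pN_1\arrow\lll_0$ is onto, with kernel $\nu$. So the space
$$E=\{w\in T_pN_1: \mu(w)\in\R y\}$$
has dimension $\dim\nu+1$. For $w\in E$, the vector $\nabla_wX^*$ is tangent to
$N_1$. By counting dimensions, there is a nonzero $w\in E$ for which the
$\nu$-component of $\nabla_wX^*$ is zero. Thus there is a $Z\in\lll_0$ with
$$Z^*(p)=-2\nabla_wX^*.$$
The vectors $v$ and $w$ are $H$-horizontal. They are linearly independent, since
$\mu(v)=x$ is not in $\R y$. Also, $[X,\mu(w)]=0$, and so Lemma \ref{killing} gives
$\la v,\nabla_wZ^*\ra=\la\nabla_wX^*,Z^*\ra$.

Now consider $\psi(s)=\Phi(\exp_p(sw),X+sZ)$, which has a minimum at $s=0$. Since
$X^*$ is a Jacobi field along $\exp_p(sw)$,
\begin{align*}
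\tfrac{1}{2}\psi''(0)&=|\nabla_wX^*|^2-R(v,w)
 +2\la\nabla_wX^*,Z^*\ra+2\la v,\nabla_wZ^*\ra+|Z^*|^2\\
&=|\nabla_wX^*|^2-R(v,w)+4\la\nabla_wX^*,Z^*\ra+|Z^*|^2\\
&=-R(v,w)-3|\nabla_wX^*|^2.
\end{align*}
This is nonnegative. By Lemma \ref{killing}, $R_{N/H}(v,w)\leq 0$, a contradiction.
\qed

\begin{corollary}
\label{hopf}
Let $M$ be the quotient of a homogeneous Riemannian manifold by a free isometric
action of any compact Lie group. If $M$ has positive curvature and even dimension,
then $\chi(M)>0$.

If a biquotient $G\quot U$ has a quotient metric of positive curvature, then
$\rank U=\rank G$ in even dimensions and $\rank U=\rank G-1$ in odd dimensions.
\end{corollary}

{\bf Proof. }Passing to a finite cover, we can write $M=H\backslash G/K$ with all
three groups compact and connected, where $H\times K$ acts freely on $G$ modulo a
finite kernel. Then $\rank H+\rank K\leq\rank G$, and the difference is congruent
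to $\dim M$ modulo 2. By Theorem \ref{rank}, the difference is at most 1. So the
ranks are equal when $M$ has even dimension. A biquotient of equal rank has
positive Euler characteristic, namely the ratio of the orders of the Weyl groups
\cite{Singhof}.

For the second statement, apply the same argument to the transitive action of
$G\times U_R$ on $G$. Its isotropy groups are isomorphic to $U_R$. \qed

\section{Simplifying the description of a torus quotient}
\label{simplify}

We begin the proof of the ``only if'' direction of Theorem \ref{main}. Let $M=N/T$
be a simply connected torus quotient of positive curvature.

Among the compact connected transitive groups of isometries of $N$ which contain
$T$, choose one of the smallest dimension. It has a finite cover $G=G_1\times A$,
with $G_1$ simply connected and $A$ a torus. Replace $T$ by the identity component
of its inverse image in $G$. Write $N=G/K$.

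We can replace $K$ by its identity component $K^0$. Indeed, an element of $T$ with
a fixed point in $G/K^0$ acts trivially on $N$. So it is a deck transformation of
$G/K^0\arrow N$ with a fixed point, and hence it is the identity. The quotient of
$G/K^0$ by $T$ is then a connected covering of $M$, and so it is $M$.

\begin{convention}
\label{conv}
For the rest of the paper, $N=G/K$ with $G=G_1\times A$ as above and $K$ connected.
The group $G$ acts with finite kernel, and $T$ acts freely modulo its kernel. The
subscripts $1$ and $A$ denote projections to the two factors of $G$ or $\g$. We set
$$B=N/A=G_1/K_1,\qquad J=[K,K]=[K_1,K_1],\qquad P=G_1/J.$$
\end{convention}

\begin{lemma}
\label{reduce}
The space $B=G_1/K_1$ is one of those in Theorem \ref{homog}, other than case (6).
Moreover, $M$ is diffeomorphic to $P/S$, where $S$ is a torus acting freely on $P$.
Each element of $S$ acts as left multiplication by an element of the torus $T_1$,
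composed with right multiplication by an element of the center of $K_1$.
\end{lemma}

{\bf Proof. }If $B$ were a point, then $N$ would be a flat torus and $M$ would be
flat. So Corollary \ref{toruslift} shows that $B$ has a $G_1$-invariant metric of
positive curvature. It is simply connected, because $K_1$ is connected. If a simple
factor of $G_1$ acted trivially on $B$, then it would act on each $A$-orbit in $N$
commuting with $A$. It would act there through an abelian group, hence trivially,
which is impossible. Thus Theorem \ref{homog} applies to $B$.

In case (6), let $S^1$ be a maximal torus of $SU(2)$ which contains the projection
of $T$. Then $SU(3)\times S^1\times A$ contains $T$ and acts transitively on $N$.
This contradicts the choice of $G$.

The manifold $M$ is the quotient of $G_1\times A$ by the two-sided action of
$T\times K$. The homomorphism
$$T\times K\arrow A,\qquad (t,k)\mapsto t_Ak_A^{-1}$$
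is onto, because $M$ is simply connected and fibers over its cokernel. Let $U$ be
the kernel. Then $M$ is the quotient of $G_1$ by $U$, as in Totaro's reduction
(\cite{Totaro}, Lemma 3.2). The group $U$ contains $1\times J$, with abelian
quotient. Let $S$ be the compact abelian group of diffeomorphisms of $P$ induced by
$U$. Then $M=P/S$. The elements of $S$ have the stated form, because $K_1$ is the
product of $J$ and its center.

Suppose that $(t,k)\in U$ fixes a point $gJ$ of $P$. Then $g^{-1}tg=jk$ for some
$j\in J$. So $t$ has a fixed point in $N$, and hence acts trivially on $N$. It
follows that $t$ is central in $G$. So $t=jk$, and $(t,k)$ acts trivially on $P$.
Thus $S$ acts freely. Finally, $S$ is connected, because $\pi_1M$ maps onto
$\pi_0S$. \qed

We can now dispose of the first four cases of Theorem \ref{homog}.

In case (1), $\pi_1K_1=\pi_2B=0$, so $K_1$ is semisimple and $P=B$ is a sphere. In
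case (2), $P$ is the sphere $S^{2n+1}$, on which the center of $K_1$ acts by complex
scalars. In both cases $S$ acts linearly and freely on a sphere. So $S$ is trivial
or conjugate to the Hopf circle, and $M$ is a sphere or a complex projective space.

In case (3), $P=B$ and the torus $S$ acts by left translations. Every element of
$G_1$ has a fixed point in $B$, since $K_1$ has maximal rank. So $S$ is trivial and
$M=B$.

In case (4), again $P=B$ and $S$ acts by left translations. Suppose that a circle in
$SO(5)$, with coprime weights $(a,b)$, acts freely on $B$. The maximal torus of
$SO(3)$ is conjugate to each of the circles with weights $(2,\pm 1)$ and
$(1,\pm 2)$. Our circle must meet all four of them trivially. That is,
$$|a+2b|=|a-2b|=|2a+b|=|2a-b|=1.$$
The first two equations force $(a,b)=(\pm 1,0)$, which violates the last two. So
$S$ is trivial and $M=B$.

This leaves cases (5) and (7), where $P$ is $SU(3)$ or $SU(5)/Sp(2)$. Both of these
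manifolds have even dimension and Euler characteristic zero. By Corollary
\ref{hopf}, $S$ is not trivial.

\section{Planes of nonpositive curvature}
\label{planes}

In the two remaining cases we have to find the conditions on the weights, for an
arbitrary homogeneous metric on $N$. Choose $Q$ so that $\g_1$ is orthogonal to
$\aaa$, and so that $Q(x,y)=-\tr(xy)$ on $\g_1=\mathfrak{su}(n)$. Let
$\m=\kk^{\perp}$, and let $o\in N$ be the base point. The moment is an isomorphism
$T_oN\arrow\m$. Its inverse has the form $x\mapsto(\gamma x)^*(o)$, where
$\gamma\colon\m\arrow\m$ is symmetric, positive definite, and commutes with
$\Ad(K)$. Thus
$$\la a^*,b^*\ra(o)=Q(\gamma^{-1}a,b)\quad\text{for }a,b\in\m.$$

The next lemma is a version for quotients of an eigenvector argument from the
homogeneous classification (see \cite{WZ}). When $\gamma$ is a scalar on $V$, it
produces planes of the kind used by Eschenburg.

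\begin{lemma}
\label{eigen}
Let $C\subset K$ be a torus. Let $V$ be a nontrivial isotypic component of the real
representation of $C$ on $\g$, and suppose that $V\subset\m$. Let $y\in V$ be an
eigenvector for the largest eigenvalue of $\gamma$ on $V$. Let $x\in\m$ be a
nonzero vector which is fixed by $C$ and commutes with $y$. Then there is no
$g\in G$ such that $\Ad(g)x$ and $\Ad(g)y$ are both orthogonal to the Lie algebra
of $T$.
\end{lemma}

{\bf Proof. }Let $c$ be the eigenvalue of $y$. Put $X=cy$, $Y=\gamma x$,
$v=X^*(o)$, and $w=Y^*(o)$. Then $\mu(v)=y$ and $\mu(w)=x$. These vectors are
linearly independent, and $X$ commutes with both of them. By Lemma \ref{killing}
and the positive curvature of $M$, it suffices to show that
$R(v,w)+3|\nabla_wX^*|^2\leq 0$.

The vector $Y$ is fixed by $C$, and so $u=[y,Y]$ lies in $V$. We have $[X,Y]=cu$.
The Koszul formula for three Killing fields (\cite{Besse}, Lemma 7.27) gives, at
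$o$,
\begin{align*}
2\la\nabla_{Y^*}X^*,Z^*\ra
&=\la[Y^*,X^*],Z^*\ra+\la[Y^*,Z^*],X^*\ra+\la[X^*,Z^*],Y^*\ra\\
&=c\la u^*,Z^*\ra-Q([Y,Z],y)-Q([X,Z],x)\\
&=c\la u^*,Z^*\ra-Q(u,Z).
\end{align*}
That is, $2\nabla_wX^*=((c-\gamma)u)^*(o)$.

Let $f=|X^*|^2/2$. Then $o$ is a critical point of $f$, because
$Z^*f(o)=-Q([Z,X],y)=0$ for all $Z\in\g$. So we can compute $\Hess f(w,w)$ along
the curve $\exp(sY)o$. The value of $X^*$ there is the translate of the value at
$o$ of the Killing field of
$$\Ad(\exp(-sY))X=X+csu-\tfrac{1}{2}cs^2[Y,u]+\cdots.$$
Therefore
$$\Hess f(w,w)=c^2Q(\gamma^{-1}u,u)-cQ([Y,u],y)=c^2Q(\gamma^{-1}u,u)-cQ(u,u).$$
For any Killing field, $\Hess f(w,w)=|\nabla_wX^*|^2-R(v,w)$. Combining these
formulas,
\begin{align*}
R(v,w)+3|\nabla_wX^*|^2&=4|\nabla_wX^*|^2-\Hess f(w,w)\\
&=Q((c-\gamma)^2\gamma^{-1}u,u)-c^2Q(\gamma^{-1}u,u)+cQ(u,u)\\
&=Q(\gamma u,u)-cQ(u,u).
\end{align*}
This is $\leq 0$, because $u\in V$. \qed

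To apply Lemma \ref{eigen}, we need to pass from $P$ back to $N$. Let $g\in G_1$,
and let $x\in\g_1$ be orthogonal to the Lie algebra of $J$. Then $x$ defines a
cotangent vector to $P$ at $gJ$, whose value on the velocity of the curve
$g\exp(sZ)J$ is $Q(x,Z)$.

\begin{lemma}
\label{extend}
If this cotangent vector vanishes on the $S$-orbit through $gJ$, then there is a
$z\in\aaa$ such that $x+z\in\m$ and $\Ad(g)(x+z)$ is orthogonal to the Lie algebra
$\ttt$ of $T$.
\end{lemma}

{\bf Proof. }The assumption says that the linear function
$$(\tau,\kappa)\mapsto Q(\Ad(g)x,\tau_1)-Q(x,\kappa_1)$$
on $\ttt\oplus\kk$ vanishes on the Lie algebra of $U$. That Lie algebra is the
kernel of $(\tau,\kappa)\mapsto\tau_A-\kappa_A$. So the function is equal to
$-Q(z,\tau_A-\kappa_A)$ for some $z\in\aaa$. Setting $\tau=0$ and then $\kappa=0$
gives the two conclusions. \qed

\section{Quotients of $SU(3)$}
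\label{su3}

Suppose that we are in case (5) of Theorem \ref{homog}. Then $K$ is a torus and
$P=SU(3)$. The torus $S$ has dimension 1 or 2. Eschenburg showed that the quotient
of $SU(3)$ by a free two-sided action of a 2-torus is either $SU(3)/T^2$ or the
twisted flag manifold (\cite{EschenburgHab}; see also \cite{ZillerHab, DeVito}).
So we can assume that $S$ is a circle.

Let $e_1,e_2,e_3$ be a unitary basis of $\C^3$ which diagonalizes $T_1$, and let
$f_1,f_2,f_3$ be one which diagonalizes $K_1$. In these bases, $S$ acts with
weights $p$ on the left and $q$ on the right, where $\sum p_i=\sum q_i=0$. So
$M=E_{p,q}$. Suppose that some $q_i$ lies in the interval $I=[\min p,\max p]$. We
will derive a contradiction from Lemma \ref{eigen}, with $C=K$.

Write $\g_{ij}\subset\mathfrak{su}(3)$ for the real root space determined by $f_i$
and $f_j$. We claim that the basis $f_1,f_2,f_3$ can be chosen so that $q_1\in I$,
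the space $\g_{23}$ lies in a nontrivial isotypic component $V\subset\m$ of $K$,
and $\g_{23}$ contains an eigenvector $y$ for the largest eigenvalue of $\gamma$ on
$V$.

First suppose that $K_1$ is a maximal torus, or a circle whose three weights $k_i$
are distinct. In the second case the $k_i$ are nonzero and have sum zero, so their
three differences are nonzero and distinct up to sign. In both cases, the three
root spaces are nontrivial isotypic components. We renumber so that $q_1\in I$, and
take $V=\g_{23}$.

Otherwise, $K_1$ is the circle with weights $(1,1,-2)$, and
$q=(\lambda,\lambda,-2\lambda)$ for some $\lambda$. Since $\sum p_i=0$, the
interval $I$ contains $-r/2$ whenever it contains $r$. So $q_1=q_2$ lies in $I$.
Take $V=\g_{13}\oplus\g_{23}$. The group $SU(2)$ acting on the span of $f_1$ and
$f_2$ is transitive on the unit sphere of $V$. So we can change $f_1$ and $f_2$ to
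put the required eigenvector in $\g_{23}$. This proves the claim.

Choose $a\neq b$ with $p_a=\min p$ and $p_b=\max p$, and let $c$ be the remaining
index. Since $q_1\in I$, there is a unit vector $u$ in the span of $e_a$ and $e_b$
with $\la\diag(p)u,u\ra=q_1$. Choose $g\in SU(3)$ which sends $f_1$ to $u$, sends
$f_2$ into the span of $e_a$ and $e_b$, and sends $f_3$ into $\C e_c$.

Let $x$ be the traceless part of $\sqrt{-1}$ times the orthogonal projection onto
$\C f_1$. The value of the corresponding cotangent vector at $g$ on the generator
of $S$ is $\la\diag(p)u,u\ra-q_1=0$. By Lemma \ref{extend}, there is a $z\in\aaa$
such that $x+z\in\m$ and $\Ad(g)(x+z)\perp\ttt$. The vector $x+z$ is fixed by $K$
and commutes with $y$. The matrix of $\Ad(g)y$ in the basis $e_1,e_2,e_3$ has zero
diagonal, and so $\Ad(g)y\perp\ttt$ as well. This contradicts Lemma \ref{eigen}.

Thus $M$ is a positive Eschenburg space.

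\section{Quotients of $SU(5)/Sp(2)$}
\label{su5}

Finally, suppose that we are in case (7). As in section \ref{positive}, write
$P=U(5)/(Sp(2)\times U(1))$. Right multiplication by the element
$\diag(z,z,z,z,z^{-4})$ of the center of $K_1$ acts on $P$ in the same way as left
multiplication by the scalar $z$. Let $e_1,\ldots,e_5$ be a unitary basis of $\C^5$
which diagonalizes $T_1$, and let $D$ be the diagonal torus of $U(5)$ in this
basis. The kernel of the action of $D$ on $P$ is $\{\pm 1\}$. So $S$ is a subtorus
of $D/\{\pm 1\}$.

The next lemma is presumably contained in Eschenburg's classification of free
torus actions of maximal rank \cite{EschenburgHab}, but a direct proof is short.

\begin{lemma}
\label{circle}
The torus $S$ is a circle.
\end{lemma}

{\bf Proof. }For $a\neq b$, let $\chi_{ab}$ be the character $d\mapsto d_ad_b$ of
$S$. An element of $D$ has a fixed point in $P$ exactly when it is conjugate into
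$Sp(2)\times U(1)$. Equivalently, $\chi_{ab}$ and $\chi_{cd}$ are both trivial on it
for some two disjoint pairs $ab$ and $cd$. Since $S$ acts freely, $\chi_{ab}$ and
$\chi_{cd}$ generate the character lattice $\Lambda$ of $S$ for any two disjoint
pairs. So $S$ has dimension at most 2, and we know that it is not trivial.

Suppose that $\Lambda$ has rank 2, and write it additively. Color each pair $ab$ by
the class of $\chi_{ab}$ in $\Lambda/2\Lambda$. There are three possible colors, the
nonzero classes, and disjoint pairs have different colors.

For each index $e$, split the other four indices into two pairs $ab$ and $cd$. The
character $\omega_e=\chi_{ab}+\chi_{cd}$ does not depend on the splitting. Its class
modulo 2 is the color which is used by neither $ab$ nor $cd$. It follows that every
pair with the color of $\omega_e$ contains $e$.

Two of the five characters $\omega_e$ have the same color, say $\omega_4$ and
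$\omega_5$. Then no pair other than $45$ has this color. So the five pairs
$$12,\quad 34,\quad 15,\quad 24,\quad 35$$
use only two colors. But each of them is disjoint from the next, in cyclic order,
and an odd cycle cannot be colored with two colors. \qed

So $M$ is a Bazaikin space, with weights $q_1,\ldots,q_5$ say. We show that the
sums $q_a+q_b$ are all positive or all negative. Reversing the circle if necessary,
it will follow that $M$ is a positive Bazaikin space.

Suppose not. One can go from any pair of indices to any other by changing one index
at a time. So there are distinct indices $a,b,c$ with $q_a+q_b\leq 0\leq q_a+q_c$.
There is then a unit vector $u$ in the span of $e_b$ and $e_c$ such that the plane
$\Pi$ spanned by $e_a$ and $u$ satisfies
$$\tr(\diag(q)\,\pi_{\Pi})=0.$$
Here $\pi_{\Pi}$ is the orthogonal projection onto $\Pi$. Let $d$ and $e$ be the two
remaining indices.

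Choose a unitary basis $f_1,\ldots,f_5$ of $\C^5$ such that $Sp(2)$ fixes $f_5$, and
such that $f_1,f_2$ span one quaternionic line and $f_3,f_4$ span another. Let
$\pi$ be the orthogonal projection onto the span of $f_1$ and $f_2$. Choose
$g\in SU(5)$ which sends this span to $\Pi$, sends $f_3$ into $\C e_d$, and sends
$f_5$ into $\C e_e$.

The element $\sqrt{-1}\,\pi$ of $\mathfrak{u}(5)$ is orthogonal to
$\mathfrak{sp}(2)\oplus\mathfrak{u}(1)$, and so it defines a cotangent vector to $P$
at the point given by $g$. The value of this cotangent vector on the generator of
$S$ is $\tr(\diag(q)\,\pi_{\Pi})=0$. In the description $P=SU(5)/Sp(2)$, the same
cotangent vector is defined by the traceless part $x$ of $\sqrt{-1}\,\pi$. By Lemma
\ref{extend}, there is a $z\in\aaa$ such that $x+z\in\m$ and
$\Ad(g)(x+z)\perp\ttt$.

Let $C$ be the identity component of the center of $K$. It projects onto the circle
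$\diag(\zeta,\zeta,\zeta,\zeta,\zeta^{-4})$ in $K_1$, and so it fixes $x+z$. Let
$V\cong\C^4$ be the orthogonal complement of
$\mathfrak{s}(\mathfrak{u}(4)\oplus\mathfrak{u}(1))$ in $\mathfrak{su}(5)$. This is a
nontrivial isotypic component of $C$, and it is contained in $\m$. Since $Sp(2)$
acts transitively on the unit sphere of $V$, the map $\gamma$ is a scalar on $V$.

Let $y\in V$ be a nonzero vector in the root space determined by $f_3$ and $f_5$.
It commutes with $x+z$. The matrix of $\Ad(g)y$ in the basis $e_1,\ldots,e_5$ has
zero diagonal, and so $\Ad(g)y\perp\ttt$. This contradicts Lemma \ref{eigen}.

Thus $M$ is a positive Bazaikin space. All the cases of Theorem \ref{homog} have
now been treated, and the proof of Theorem \ref{main} is complete. \qed

\end{document}
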